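\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\OK}{\mathcal{O}_{K}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Res}{\mathrm{Res}}

\title[Open $p$-adic Galois images for explicit hypersurfaces]{Explicit open image results for $p$-adic Galois representations attached to hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

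\begin{document}

\begin{abstract}
Let $X$ be a smooth hypersurface of dimension $n \geq 2$ and degree $d \geq 3$ over $\qq$. For most $X$, the image of Galois acting on primitive cohomology is known to be open in the group of similitudes, but the proof names no such $X$. Our first main result gives one for every $(n, d)$ outside the four cases of Hodge level at most $1$. Its equation has $n + 3$ terms, and its only coefficient different from $1$ is $p^{\pm 1}$ for a prime $p$. Its $p$-adic Galois image is open, and its $\ell$-adic cohomology is semisimple for every $\ell$. The proof rests on our second main result, an analogue of Eisenstein's criterion: a congruence modulo $p^{2}$ forces the primitive $p$-adic cohomology to be absolutely irreducible under every open subgroup of the decomposition group at $p$. We deduce the $p$-adic Tate conjecture over $\qq$ for all powers of our examples.
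\end{abstract}

\maketitle

\section{Introduction} \label{S1}

Let $X \subset \proj^{n + 1}$ be a smooth hypersurface of degree $d \geq 3$ and dimension $n \geq 2$ over $\qq$, and write $G_{F}$ for the absolute Galois group of a field $F$. For each prime $\ell$, let $V_{\ell}$ be the primitive part of $H^{n}(X_{\bar{\qq}}, \qq_{\ell})$. Cup product gives a nondegenerate pairing $\langle \cdot, \cdot \rangle$ on $V_{\ell}$, which is symmetric for even $n$ and alternating for odd $n$. We denote its group of similitudes by $\Sim(V_{\ell})$. The group $G_{\qq}$ multiplies the pairing by the $(-n)$th power of the cyclotomic character, so its image $G_{\ell}$ is a closed subgroup of $\Sim(V_{\ell})$. We assume throughout that
\begin{equation} \label{eq excluded}
(n, d) \notin \{(2, 3), (3, 3), (3, 4), (5, 3)\}.
\end{equation}
Equivalently, at least three of the primitive Hodge numbers of $X$ are nonzero.

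The monodromy group of the universal hypersurface is Zariski dense in the orthogonal or symplectic group (\cite{beauville}). Together with the specialization argument of Serre \cite{serre-ribet} and Terasoma \cite{terasoma}, this shows that $G_{\ell}$ is open in $\Sim(V_{\ell})$ for all $X$ outside a thin set. A. Cadoret and A. Tamagawa \cite{ct} proved that a pencil with dense monodromy has only finitely many exceptional rational fibers. Recently G. Baldi, G. Binyamini and D. Urbanik \cite{bbu} proved the density of algebraic parameters which are Hodge generic, and of those which satisfy the Mumford--Tate conjecture. These theorems leave open the problem of writing down, for given $n$ and $d$, a hypersurface with open Galois image. For hyperelliptic Jacobians there are simple criteria (see for instance \cite{zarhin}, \cite{hall} and \cite{yelton}). They depend on Faltings' theorems or on a concrete description of the $2$-torsion, and for hypersurfaces even the semisimplicity of $V_{\ell}$ is only conjectural.

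A much weaker form of the problem already has a long history, namely that of exhibiting a surface of degree $d$ over $\qq$ with geometric Picard number $1$. T. Shioda \cite{shioda} did this for prime $d \geq 5$, using surfaces whose Galois images are virtually abelian. The case $d = 4$, a challenge attributed to Mumford, was settled by R. van Luijk \cite{vanluijk} by counting points at two primes. Refinements in \cite{akr}, \cite{ej} and \cite{cs} allow one to treat other individual hypersurfaces by computer. We know of no published construction of open Galois images which works in all degrees, even for $n = 2$.

The purpose of this paper is to give such a construction for all $n$ and $d$ satisfying (\ref{eq excluded}). Here and below we write
$$m = n + 2, \qquad e = d - 1, \qquad N = e^{n + 1},$$
we let $v_{p}$ be the valuation with $v_{p}(p) = 1$, and we put
$$P_{t} = t^{(-1)^{n}} x_{1}^{d} + x_{1}x_{2}^{d - 1} + x_{2}x_{3}^{d - 1} + \dots + x_{m - 1}x_{m}^{d - 1} + x_{m}^{d}.$$
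We call a hypersurface over $\qq_{p}$ \textit{Eisenstein} if it is defined by $P_{t} + p^{2}Q$, where $v_{p}(t) = 1$ and $Q \in \zz_{p}[x_{1}, \dots, x_{m}]$ is any form of degree $d$.

\begin{thm} \label{thm main1}
Let $X$ be the hypersurface $P_{t} = 0$, where $t \equiv -1 \pmod{N}$ is a positive integer. Suppose that $v_{p}(t) = 1$ for some prime $p > d(N - 1)$ with $p \equiv -1 \pmod{N}$; for instance, one may take $t = p$. Then $X$ is smooth, and the following hold.

a) The subgroup $G_{p} \subset \Sim(V_{p})$ is open.

b) For every prime $\ell$, the representation $V_{\ell}$ of $G_{\qq}$ is semisimple, and the Zariski closure of $G_{\ell}$ contains a maximal torus of $\Sim(V_{\ell})$.
\end{thm}

\begin{thm} \label{thm main2}
Let $p > d(N - 1)$ be a prime, let $X$ be an Eisenstein hypersurface over $\qq_{p}$, and let $V_{p}$ be the primitive part of $H^{n}(X_{\bar{\qq}_{p}}, \qq_{p})$. Then $X$ is smooth, and the following hold.

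a) If $n$ is even, no nonzero vector of $V_{p}(n/2)$ is fixed by an open subgroup of $G_{\qq_{p}}$.

b) If $p \equiv -1 \pmod{N}$, every open subgroup of $G_{\qq_{p}}$ acts absolutely irreducibly on $V_{p}$.
\end{thm}

\begin{rmk} \label{rmk scope}
By Linnik's theorem, the prime in Theorem \ref{thm main1} can be taken smaller than a fixed power of $dN$. We prove openness only at primes $p$ satisfying the hypotheses; at the remaining primes we obtain only part (b). In the four cases excluded by (\ref{eq excluded}), a Tate twist of $V_{\ell}$ has finite image or comes from an abelian variety, and we do not treat them.
\end{rmk}

\begin{cor} \label{cor cycles}
a) Let $X$ and $p$ be as in Theorem \ref{thm main1}. For all $r$ and $j$, the $G_{\qq}$-invariants of $H^{2j}(X^{r}_{\bar{\qq}}, \qq_{p}(j))$ are spanned by products of pullbacks of the hyperplane class and of the diagonal of $X \times X$. In particular, the Tate conjecture over $\qq$ with $\qq_{p}$-coefficients holds for every power of $X$.

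b) For every $d \geq 4$ and every prime $p > d(d - 1)^{3} - d$, the geometric Picard group of the surface
$$p\,x^{d} + xy^{d - 1} + yz^{d - 1} + zw^{d - 1} + w^{d} = 0$$
is generated by the hyperplane class.
\end{cor}

\begin{proof}
By the K\"{u}nneth formula, (a) is a statement about invariants in Tate twists of tensor powers of $V_{p}$. For odd $n$, Theorem \ref{thm main1}(a) shows that these are invariants of the symplectic group. For even $n$ they are invariants of the full orthogonal group, because an inertia element at a prime other than $p$ acts as a reflection (Lemma \ref{lemma node}). By classical invariant theory, they are spanned by products of copies of the tensor dual to $\langle \cdot, \cdot \rangle$. Up to sign, this tensor differs from the diagonal by a polynomial in the two hyperplane classes.

In (b), every divisor class is fixed by an open subgroup of $G_{\qq_{p}}$, so the Picard number is $1$ by Theorem \ref{thm main2}(a). The Picard group is torsion free and the hyperplane class is indivisible by \cite[XI, Th\'{e}or\`{e}me 1.8]{sga7}.
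\end{proof}

The main point of the proofs is that an Eisenstein hypersurface acquires good reduction over a tame extension of ramification index $N$, and that inertia acts on the crystalline cohomology of the reduction with pairwise distinct characters. Subrepresentations therefore correspond to subsets of one basis, and we compute the Hodge filtration in this basis modulo $p$. The use of the Hodge filtration on crystalline cohomology to obstruct cycles goes back to Berthelot and Ogus \cite{bo83}; see also \cite{mp} and \cite{cs}. The pencil $P_{t}$ is hypergeometric, and pencils of this shape are used by Roberts and Rodriguez Villegas \cite{rrv} to realize the Hodge numbers of hypersurfaces. The function $\lambda$ below is a form of the zigzag function of Corti and Golyshev \cite{cg}. We pass from irreducibility to openness by means of the inertia at a prime where the hypersurface acquires a node, as is done for Jacobians in \cite{hall} and \cite{yelton}.

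In \S\ref{S2} we describe the filtered $\varphi$-module of an Eisenstein hypersurface (Proposition \ref{prop local}). In \S\ref{S3} we show that no nontrivial coordinate projection preserves its filtration. In \S\ref{S4} we prove Theorems \ref{thm main2} and \ref{thm main1}(a), along with a more general criterion for openness (Theorem \ref{thm criterion}). Theorem \ref{thm main1}(b) is proved in \S\ref{S5}.

\section{Eisenstein hypersurfaces over local fields and their Hodge filtrations} \label{S2}

We begin with the exponents of the polynomial
$$F_{s} = y_{1}^{d} + y_{1}y_{2}^{e} + \dots + y_{m - 1}y_{m}^{e} + s\,y_{m}^{d}.$$
Let $E_{1}, \dots, E_{m} \in \zz^{m}$ be the exponent vectors of its first $m$ monomials, and let $E_{0}$ be that of $y_{m}^{d}$. Let $L \subset \zz^{m}$ be the lattice of vectors $a$ whose coordinate sum $|a|$ is divisible by $d$. Each $a \in L$ can be written uniquely as $\sum_{i = 1}^{m} u_{i}E_{i}$ with $u_{i} \in \qq$, where
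\begin{equation} \label{eq coordinates}
a_{1} = du_{1} + u_{2}, \qquad a_{i} = eu_{i} + u_{i + 1} \ \ (1 < i < m), \qquad a_{m} = eu_{m}.
\end{equation}
We have $\sum u_{i} = |a|/d$. In particular $NE_{0} = \sum_{i = 1}^{m} \gamma_{i}E_{i}$, with
\begin{equation} \label{eq gamma}
\gamma_{1} = (-1)^{m - 1}, \qquad \gamma_{i} = (-1)^{m - i}de^{i - 2} \ \ (2 \leq i \leq m), \qquad \textstyle\sum_{i} \gamma_{i} = N.
\end{equation}
The span of $E_{1}, \dots, E_{m}$ has index $dN$ in $\zz^{m}$, hence index $N$ in $L$. Since $\gamma_{1} = \pm 1$, the quotient of $L$ by this span is cyclic and generated by $E_{0}$. We say that $a \in L$ has \textit{class} $k \in \zz/N\zz$ if it has the same image as $kE_{0}$.

\begin{dfn} \label{dfn admissible}
For $k \in \zz$, let $u_{i}(k)$ be the number congruent to $k\gamma_{i}/N$ modulo $\zz$ which lies in $(0, 1]$ if $\gamma_{i} > 0$ and in $[0, 1)$ if $\gamma_{i} < 0$. Put
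$$a(k) = \sum_{i = 1}^{m} u_{i}(k)E_{i}, \qquad \lambda(k) = \sum_{i = 1}^{m} u_{i}(k).$$
We call $k$ \textit{admissible} if the number of $i$ with $u_{i}(k) \in \zz$ is even.
\end{dfn}

All of this depends only on $k$ modulo $N$. The vector $a(k)$ lies in $L$ and has class $k$. Its coordinates are positive by (\ref{eq coordinates}), because the $\gamma_{i}$ alternate in sign and $\gamma_{m} > 0$. Since $\gamma_{i} \mid \gamma_{i + 1}$, the indices with $u_{i}(k) \in \zz$ form a final segment of $\{1, \dots, m\}$, which is empty exactly when $e \nmid k$. Thus every $k$ not divisible by $e$ is admissible. If $k$ is admissible, its integral coordinates $u_{i}(k)$ come in pairs $(0, 1)$, so $-k$ is admissible and
\begin{equation} \label{eq symmetry}
\lambda(-k) = m - \lambda(k).
\end{equation}

We write $y^{a - 1}$ for $\prod y_{i}^{a_{i} - 1}$. The following basis is essentially that of Kreuzer \cite{kreuzer}; we include a proof because we need it in characteristic $p$.

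\begin{lemma} \label{lemma basis}
Over any field in which $de \neq 0$, the hypersurface $F_{0} = 0$ is smooth. The monomials $y^{a(k) - 1}$, for admissible $k \in \zz/N\zz$, form a basis of the part of the Jacobian ring of $F_{0}$ in degrees congruent to $-m$ modulo $d$.
\end{lemma}

\begin{proof}
With the convention $y_{m + 1} = 0$, the relations of the Jacobian ring are
\begin{equation} \label{eq jacobian}
y_{2}^{e} = -dy_{1}^{e}, \qquad y_{i + 1}^{e} = -ey_{i - 1}y_{i}^{e - 1} \ \ (2 \leq i \leq m).
\end{equation}
Multiplying the $i$th relation by $y_{i}$ and descending from $i = m$ gives $y_{1}^{d} = 0$. Then (\ref{eq jacobian}) shows that every $y_{i}$ is nilpotent, which proves smoothness. It also shows that the ring is spanned by the monomials $y^{a - 1}$ with $1 \leq a_{1} \leq d$ and $1 \leq a_{i} \leq e$ for $i \geq 2$.

Take such an $a \in L$ with $y^{a - 1} \neq 0$. Let $i \equiv m \pmod{2}$ be the least nonnegative index for which $(a_{i + 1}, \dots, a_{m}) = (1, e, \dots, 1, e)$, where $i = m$ is allowed. Put $\mu = (y_{i + 2}y_{i + 4} \cdots y_{m})^{e - 1}$. Repeated use of (\ref{eq jacobian}) gives $y_{i + 1}^{e}\mu = 0$. Suppose that $i \geq 1$ and that $a_{i}$ attains its upper bound. Then either $i = 1$, or $a_{i - 1} \geq 2$ by the minimality of $i$. So $y^{a - 1}$ is divisible by $y_{1}^{e}\mu$ or by $y_{i - 1}y_{i}^{e - 1}\mu$ respectively. This is a scalar multiple of $y_{i + 1}^{e}\mu = 0$, a contradiction. Solving (\ref{eq coordinates}), we now find that $(u_{i + 1}, \dots, u_{m}) = (0, 1, \dots, 0, 1)$ and that $u_{1}, \dots, u_{i} \in (0, 1)$. Hence $a = a(k)$ with $k$ admissible, and the stated monomials span.

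It remains to count. The Jacobian ring has Hilbert series $(1 + T + \dots + T^{e - 1})^{m}$, so the part in question has dimension
\begin{equation} \label{eq betti}
b = \frac{e^{m} + (-1)^{m}e}{d} = e^{m - 1} - e^{m - 2} + \dots + (-1)^{m}e.
\end{equation}
The number of $k \in \zz/N\zz$ with at least $j$ integral coordinates $u_{i}(k)$ is $e^{m - 1 - j}$ for $j < m$, and is $1$ for $j = m$. The number of admissible classes is the alternating sum of these numbers, which is $b$.
\end{proof}

The monomial $y^{a(k) - 1}$ has degree $d\lambda(k) - m$. So the values of $\lambda$ on admissible integers are exactly the integers from $\lambda_{\min} = \lceil m/d \rceil$ to $\lambda_{\max} = m - \lceil m/d \rceil$, and (\ref{eq excluded}) says that
\begin{equation} \label{eq three levels}
\lambda_{\max} - \lambda_{\min} \geq 2.
\end{equation}

For the rest of this section we fix a prime $p > d(N - 1)$. Let $\mathcal{X}_{0}$ be the smooth hypersurface $F_{0} = 0$ over $\zz_{p}$. Let $H$ be its primitive de Rham cohomology, which is also the primitive crystalline cohomology of its special fiber. The pairing on $H$ is perfect because $p \nmid d$. For $a \in L$ with positive coordinates and $|a| = jd$, put
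$$[a] = (j - 1)! \ \Res \frac{y^{a - 1}\Omega}{F_{0}^{j}} \in H[1/p], \qquad \Omega = \sum_{i} (-1)^{i - 1} y_{i}\, dy_{1} \wedge \dots \wedge \widehat{dy_{i}} \wedge \dots \wedge dy_{m}.$$
Griffiths' theorem \cite{griffiths} says that $[a] \in \Fil^{n + 1 - j}$, and that $y^{a - 1} \mapsto [a]$ identifies the Jacobian ring in degree $jd - m$ with $\Fil^{n + 1 - j}/\Fil^{n + 2 - j}$. For $j \leq n + 1$ this holds over $\zz_{p}$, since $p$ does not divide $d \cdot (n + 1)!$ (see \cite[Theorem 2.2.5 and \S3]{akr}). By Lemma \ref{lemma basis}, the classes
$$\varepsilon_{k} = [a(k)] \qquad (k \in \zz/N\zz \ \text{admissible})$$
form a $\zz_{p}$-basis of $H$, and $\Fil^{i}H$ is spanned by those with $\lambda(k) \leq n + 1 - i$.

Define integers $w_{i} = (1 - (-e)^{m - i})/d$. They satisfy
\begin{equation} \label{eq weights}
dw_{1} = 1 + (-1)^{n}N, \qquad w_{i - 1} + ew_{i} = 1, \qquad w_{m} = 0, \qquad dw_{i} \leq 1 + N.
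\end{equation}
For $\zeta \in \mu_{N}$, the substitution $y_{i} \mapsto \zeta^{w_{i}}y_{i}$ multiplies $F_{0}$ by $\zeta$. It therefore defines an automorphism of $\mathcal{X}_{0}$ over $\zz_{p}[\mu_{N}]$, which multiplies $[a]$ by $\zeta$ to the power $\sum a_{i}w_{i} - |a|/d$. This exponent is additive in $a$, is divisible by $N$ for $a = E_{1}, \dots, E_{m}$, and is $-1$ for $a = E_{0}$. So $[a]$ is multiplied by $\zeta^{-k}$ when $a$ has class $k$. In particular, $[a] = 0$ if the class of $a$ is not admissible.

\begin{lemma} \label{lemma units}
If $k$ and $k + r$ are admissible and $0 \leq r < N$, then $[a(k) + rE_{0}] \in \zz_{p}^{\times}\varepsilon_{k + r}$.
\end{lemma}

\begin{proof}
Let $a = \sum u_{i}E_{i} \in L$ have positive coordinates, with $|a| = jd$. For $B = y_{h}y^{a - 1}$, the forms $(\partial B/\partial y_{h})\Omega/F_{0}^{j}$ and $jB(\partial F_{0}/\partial y_{h})\Omega/F_{0}^{j + 1}$ are cohomologous. This says that $a_{h}[a] = \sum_{i = 1}^{m} (E_{i})_{h}[a + E_{i}]$ for every $h$. Since $E_{1}, \dots, E_{m}$ are linearly independent, we get
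\begin{equation} \label{eq contiguity}
[a + E_{i}] = u_{i}[a] \qquad (1 \leq i \leq m).
\end{equation}

Now take $a = a(k) + rE_{0}$, so that $u_{i} = u_{i}(k) + r\gamma_{i}/N$. If $\gamma_{i} < 0$, then $u_{i} < 1$, and we add copies of $E_{i}$ until this coordinate becomes $u_{i}(k + r)$. Call the resulting vector $a'$. The factors contributed by (\ref{eq contiguity}) lie in $[r\gamma_{i}/N, 0)$. If $\gamma_{i} > 0$, then $u_{i} > 0$, so $a'$ is also obtained from $a(k + r)$ by adding copies of these $E_{i}$. This time the factors lie in $(0, r\gamma_{i}/N]$.

By (\ref{eq gamma}), a factor belonging to an index $i \geq 2$ lies in $e^{i - m - 1}\zz$ and has absolute value at most $rde^{i - m - 1}$. A factor belonging to $i = 1$ lies in $N^{-1}\zz$ and has absolute value at most $r/N$. So every factor is a power of $e$ times a nonzero integer of absolute value at most $d(N - 1) < p$, and is a $p$-adic unit.
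\end{proof}

Let $X$ be the Eisenstein hypersurface $P_{t} + p^{2}Q = 0$. Choose $\pi$ with $\pi^{N} = t$, and put $K_{0} = \qq_{p}(\mu_{N})$ and $K = K_{0}(\pi)$. Then $K_{0}/\qq_{p}$ is unramified, with Frobenius $\sigma$, and $\pi$ is a uniformizer of $K$. We identify the inertia group $I = \Gal(K/K_{0})$ with $\mu_{N}$ by $\tau \mapsto \tau(\pi)/\pi$. For a representation $W$ of $G_{\qq_{p}}$ which is crystalline over $K$, put $D(W) = (W \otimes B_{\mathrm{cris}})^{G_{K}}$. This is a $K_{0}$-vector space with a $\sigma$-linear Frobenius $\varphi$, a linear action of $I$, and a filtration on $D(W) \otimes_{K_{0}} K$. The functor $D$ is exact and faithful, and it commutes with tensor products and duals. We can now state the main result of this section.

\begin{prop} \label{prop local}
The hypersurface $X$ is smooth, and $V_{p}$ is crystalline over $K$. The space $D = D(V_{p})$ has a basis $\{\varepsilon_{k}\}$, indexed by the admissible classes, with the following properties.

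a) An element $\zeta \in I$ multiplies $\varepsilon_{k}$ by $\zeta^{-k}$. The pairing $\langle \varepsilon_{j}, \varepsilon_{k} \rangle$ is a unit if $j + k \equiv 0 \pmod{N}$ and is zero otherwise.

b) We have $\varphi(\varepsilon_{k}) = f_{k}\varepsilon_{pk}$, with $v_{p}(f_{k}) = n + 1 - \lambda(k)$.

c) Let $\Lambda = \bigoplus \OK\varepsilon_{k}$. The image of $\Fil^{i} \cap \Lambda$ in $\Lambda/\pi\Lambda$ is spanned by the $\varepsilon_{k}$ with $\lambda(k) \leq n + 1 - i$. For each admissible integer $k$, there is an element $\omega_{k} \in \Fil^{n + 1 - \lambda(k)} \cap \Lambda$ such that
\begin{equation} \label{eq omega}
\omega_{k} \equiv \sum_{\substack{k \leq j < k + N \\ j \ \mathrm{admissible}}} c_{k, j}\,\pi^{j - k}\varepsilon_{j} \pmod{\pi^{N}\Lambda}, \qquad \text{with all } c_{k, j} \in \zz_{p}^{\times}.
\end{equation}
\end{prop}

\begin{proof}
Substitute $x_{i} = \pi^{-w_{i}}y_{i}$. By (\ref{eq weights}), we have $\pi P_{t}(x) = F_{\pi}(y)$, and every coefficient of $\pi p^{2}Q(x)$ as a polynomial in $y$ lies in $p\OK$. So $X_{K}$ has a model $\mathcal{Y}$ over $\OK$ whose equation is congruent to $F_{\pi}$ modulo $p$. Its special fiber is $F_{0} = 0$, so $\mathcal{Y}$ and $X$ are smooth. The action of $\zeta \in I$ on $X_{K}$ extends to $\mathcal{Y}$ and induces $y_{i} \mapsto \zeta^{w_{i}}y_{i}$ on the special fiber. The crystalline comparison theorem (\cite{faltings}, \cite{tsuji}) shows that $V_{p}$ is crystalline over $K$. It identifies $D$ with $H \otimes K_{0}$, compatibly with the pairing, with Frobenius and with this action. This proves (a).

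Since $\varphi$ is $\sigma$-linear and commutes with $I$, we have $\varphi(\varepsilon_{k}) = f_{k}\varepsilon_{pk}$ for some $f_{k}$. As $n < p$, we have $\varphi(\Fil^{i}H) \subseteq p^{i}H$ by \cite{mazur}, so $v_{p}(f_{k}) \geq n + 1 - \lambda(k)$. As $\varphi$ multiplies the pairing by $p^{n}$, we also have $v_{p}(f_{k}) + v_{p}(f_{-k}) = n$. Now (\ref{eq symmetry}) forces equality, which proves (b).

For (c), let $\mathcal{H}$ be the primitive de Rham cohomology of the smooth hypersurface $F_{s} = 0$ over $\zz_{p}[[s]]$. Recall that the de Rham cohomology of a smooth hypersurface is locally free, that its Hodge filtration is by direct summands, and that both commute with base change (\cite[XI, Th\'{e}or\`{e}me 1.5]{sga7}). Define $[a]_{s}$ in the same way as $[a]$, with $F_{s}$ in place of $F_{0}$. Its Gauss--Manin derivative with respect to $s$ is $-[a + E_{0}]_{s}$. In the horizontal trivialization of $\mathcal{H}$ over $\qq_{p}[[s]]$, we therefore have
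\begin{equation} \label{eq taylor}
[a(k)]_{s} = \sum_{r \geq 0} \frac{(-s)^{r}}{r!}\,[a(k) + rE_{0}].
\end{equation}
Put $A = \zz_{p}[s]/(s^{N})$. Since $N < p$, the ideal $(p, s)$ of $A$ has divided powers. The horizontal trivialization modulo $s^{N}$ is the crystalline isomorphism $\mathcal{H} \otimes A \cong H \otimes A$. By Lemma \ref{lemma units}, the series (\ref{eq taylor}) is integral modulo $s^{N}$. It thus gives an element of $\Fil^{n + 1 - \lambda(k)}(\mathcal{H} \otimes A)$ of the shape (\ref{eq omega}), with $s$ in place of $\pi$.

The ramification index $N$ of $K$ is less than $p - 1$, so $\pi\OK$ also has divided powers. Hence the primitive de Rham cohomology of $\mathcal{Y}$ is canonically $H \otimes \OK = \Lambda$, and its Hodge filtration induces the filtration of $D \otimes K$ (\cite[\S2]{bo83}). Reducing modulo $\pi$ gives the first claim of (c). Next, we have $v_{p}(\pi^{r}/r!) \geq 1$ for all $r \geq N$. This is clear for $r < p$, and for $r \geq p$ the valuation is at least $p/N - p/(p - 1) > 1$. So the map $A \to \OK/p\OK$ sending $s$ to $\pi$ respects divided powers. It pulls back $F_{s} = 0$ to $\mathcal{Y} \otimes \OK/p\OK$. By base change in crystalline cohomology (\cite[\S7]{bo78}), the Hodge filtration of $\Lambda/p\Lambda$ is the pullback of that of $H \otimes A$. We take for $\omega_{k}$ any lift to $\Fil^{n + 1 - \lambda(k)} \cap \Lambda$ of the image of (\ref{eq taylor}).
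\end{proof}

\section{Projections preserving the Hodge filtration} \label{S3}

We keep the notation of Proposition \ref{prop local}. For a set $\Sigma$ of admissible classes, let $\Pi_{\Sigma} \in \End(D)$ be the projection which fixes $\varepsilon_{k}$ for $k \in \Sigma$ and kills the other basis vectors. Most of this section is devoted to the following statement.

\begin{prop} \label{prop projection}
If $\Pi_{\Sigma}$ preserves the filtration of $D \otimes K$, then $\Pi_{\Sigma}$ is $0$ or $1$.
\end{prop}

The proof compares neighboring admissible integers. It requires the fact that $\lambda$ cannot fall quickly.

\begin{lemma} \label{lemma steps}
If $k < k'$ are consecutive admissible integers, then $\lambda(k') \geq \lambda(k) - 1$.
\end{lemma}

\begin{proof}
We have $u_{i}(k) = k\gamma_{i}/N - \lceil k|\gamma_{i}|/N \rceil + 1$ if $\gamma_{i} > 0$, and $u_{i}(k) = k\gamma_{i}/N + \lceil k|\gamma_{i}|/N \rceil$ if $\gamma_{i} < 0$. Let $\nu_{i}$ be the number of elements of $\gamma_{i}^{-1}\zz$ in $[k/N, k'/N)$. Since $\sum \gamma_{i} = N$, we get
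$$\lambda(k') - \lambda(k) = (k' - k) - (\nu_{m} - \nu_{m - 1} + \dots \pm \nu_{1}).$$
The divisibilities $\gamma_{i} \mid \gamma_{i + 1}$ give $0 \leq \nu_{1} \leq \dots \leq \nu_{m}$, so the alternating sum is at most $\nu_{m}$. Integers not divisible by $e$ are admissible, so $k' - k \leq 2 \leq e$. Hence $\nu_{m} \leq \lceil (k' - k)d/e \rceil = k' - k + 1$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop projection})]
Give each admissible integer one of two colors, according to whether its class lies in $\Sigma$. We claim the following for admissible integers $i < j$.

(i) If $\lambda(h) > \lambda(i)$ for all admissible $h \in (i, j]$, then all admissible integers in $[i, j]$ have the same color.

(ii) If $\lambda(h) < \lambda(j)$ for all admissible $h \in [i, j)$, then the same conclusion holds.

In (i) we have $j < i + N$, because $\lambda$ has period $N$. Suppose that $h \in (i, j]$ is the first admissible integer whose color differs from that of $i$. Apply to $\omega_{i}$ whichever of $\Pi_{\Sigma}$ and $1 - \Pi_{\Sigma}$ fixes $\varepsilon_{h}$, and divide by $\pi^{h - i}$. By (\ref{eq omega}), the result is an element of $\Fil^{n + 1 - \lambda(i)} \cap \Lambda$ which is congruent to $c_{i, h}\varepsilon_{h}$ modulo $\pi$. Proposition \ref{prop local}(c) then gives $\lambda(h) \leq \lambda(i)$, a contradiction.

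The adjoint of $\Pi_{\Sigma}$ is $\Pi_{-\Sigma}$. It also preserves the filtration, since $(\Fil^{i})^{\perp} = \Fil^{n + 1 - i}$. In view of (\ref{eq symmetry}), claim (i) for $-\Sigma$ is claim (ii) for $\Sigma$.

Now let $k < k'$ be consecutive admissible integers. If $\lambda(k) < \lambda_{\max}$, let $j \geq k'$ be the first admissible integer after $k$ with $\lambda(j) > \lambda(k)$, and apply (ii) to $[k, j]$. If $\lambda(k) = \lambda_{\max}$, then $\lambda(k') > \lambda_{\min}$ by Lemma \ref{lemma steps} and (\ref{eq three levels}). In this case let $i < k$ be the last admissible integer before $k'$ with $\lambda(i) < \lambda(k')$, and apply (i) to $[i, k']$. Either way $k$ and $k'$ have the same color, so only one color occurs.
\end{proof}

We will also have to exclude endomorphisms which translate the indices of the basis. The next lemma serves only this purpose.

\begin{lemma} \label{lemma parity}
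Let $r$ be a prime dividing $e$, and put $j = \gamma_{1}N/r$. As $k$ runs over the integers not divisible by $e$, the difference $\lambda(k + j) - \lambda(k)$ takes both of the values $0$ and $1$.
\end{lemma}

\begin{proof}
Since $e \mid j$, none of the numbers $u_{i}(k)$ and $u_{i}(k + j)$ is an integer, so they are given by fractional parts $\{\cdot\}$. For $i \geq 3$ we have $j\gamma_{i}/N \in \zz$, and these indices contribute nothing to the difference. Put $x = \gamma_{1}k/N$. Using $\gamma_{2} = -d\gamma_{1}$ and $d \equiv 1 \pmod{r}$, we obtain
$$\lambda(k + j) - \lambda(k) = \big(\{x + 1/r\} - \{x\}\big) + \big(\{-dx - 1/r\} - \{-dx\}\big).$$
For $0 < x < 1/2$, this is $0$ if $\{-dx\} \geq 1/r$ and $1$ otherwise.

By (\ref{eq excluded}) we have $m \geq 6$ when $e = 2$, so in all cases $N > e(2e + 1)$. For $x = 1/N$ we have $\{-dx\} = 1 - d/N \geq 1/2$, and the difference is $0$. Next choose $h \in \{\lfloor N/d \rfloor - 1, \lfloor N/d \rfloor\}$ not divisible by $e$, and take $x = h/N$. Then $0 < x < 1/2$ and $\{-dx\} = (N - dh)/N \leq (2e + 1)/N < 1/r$, so the difference is $1$.
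\end{proof}

\section{Proofs of the main theorems and a more general criterion} \label{S4}

We first prove the local theorem. We then show that one reflection or transvection is enough to turn it into an open image theorem, and we find such an element for the hypersurfaces $P_{t} = 0$.

\begin{proof}[Proof (of Theorem \ref{thm main2})]
Smoothness is part of Proposition \ref{prop local}. If $W \subseteq V_{p}$ is a subrepresentation of $G_{\qq_{p}}$, then $D(W)$ is stable under $I$. By Proposition \ref{prop local}(a), it is spanned by $\{\varepsilon_{k}\}_{k \in \Sigma}$ for some set $\Sigma$ of admissible classes.

For (a), let $W(n/2)$ be the space of vectors in $V_{p}(n/2)$ with open stabilizer. The group $G_{\qq_{p}}$ acts on it through a finite quotient, so $D(W) \subseteq \Fil^{n/2}$. Suppose that $\varepsilon_{j} \in D(W)$. By (\ref{eq symmetry}) and (\ref{eq three levels}), there is an admissible $k$ with $\lambda(k) \leq n/2$. Then $\omega_{k} \in \Fil^{n/2 + 1}$, so $\langle \omega_{k}, \varepsilon_{j} \rangle = 0$. But (\ref{eq omega}) shows that $\langle \omega_{k}, \varepsilon_{j} \rangle$ is a unit times $\pi^{h}$, where $0 \leq h < N$ and $h \equiv -j - k \pmod{N}$. This contradiction gives $W = 0$.

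For (b), assume that $p \equiv -1 \pmod{N}$, and let $W$ be any subrepresentation. Since $D(W)$ is stable under $\varphi$, we have $\Sigma = p\Sigma = -\Sigma$. The pairing is therefore nondegenerate on $D(W)$, and hence on $W$. The orthogonal projection onto $W$ is Galois equivariant and induces $\Pi_{\Sigma}$, so $\Pi_{\Sigma}$ preserves the filtration. Proposition \ref{prop projection} shows that $V_{p}$ is irreducible.

Let $U$ be an open normal subgroup of $G_{\qq_{p}}$. It acts semisimply on $V_{p}$, so it suffices to prove that the semisimple algebra $B = \End_{U}(V_{p})$ is $\qq_{p}$. This algebra is a subrepresentation of $\End(V_{p})$ on which $G_{\qq_{p}}$ acts through a finite quotient. It is stable under the adjoint involution $T \mapsto T^{*}$, and the form $\mathrm{tr}(TT')$ is nondegenerate on it. Consequently $\mathcal{B} = D(B)$ is a $K_{0}$-subalgebra of $\End(D)$ whose elements preserve the filtration. It is stable under $I$, under conjugation by $\varphi$ and under adjoints, and its trace form is nondegenerate. The action of $I$ gives a grading
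$$\mathcal{B} = \bigoplus_{j \in \zz/N\zz} \mathcal{B}_{j},$$
in which elements of $\mathcal{B}_{j}$ send each $\varepsilon_{k}$ to a multiple of $\varepsilon_{k + j}$ (or to zero if $k + j$ is not admissible).

An element of $\mathcal{B}_{0}$ is diagonal, and its spectral projections lie in $\mathcal{B}$. So $\mathcal{B}_{0} = K_{0}$ by Proposition \ref{prop projection}. If $T \in \mathcal{B}_{j}$ is nonzero, there is some $T' \in \mathcal{B}_{-j}$ with $\mathrm{tr}(TT') \neq 0$. Then $TT'$ is a nonzero scalar, so $T$ is invertible. It follows that each $\mathcal{B}_{j}$ has dimension at most $1$, and that the $j$ with $\mathcal{B}_{j} \neq 0$ form a subgroup of $\zz/N\zz$.

Suppose that this subgroup is nontrivial. Then it contains $j = \gamma_{1}N/r$ for some prime $r \mid e$. Choose a nonzero $T \in \mathcal{B}_{j}$, and write $T\varepsilon_{k} = c_{k}\varepsilon_{k + j}$ with $c_{k} \in K_{0}^{\times}$. The adjoint of $T$ also lies in $\mathcal{B}_{j}$, so $T^{*} = \pm T$. Comparing $\langle T\varepsilon_{k}, \varepsilon_{-k - j} \rangle$ with $\langle \varepsilon_{k}, T\varepsilon_{-k - j} \rangle$ gives
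$$v_{p}(c_{-k - j}) = v_{p}(c_{k}).$$
Moreover $\varphi T \varphi^{-1} \in \mathcal{B}_{-j}$, so $T\varphi T = \kappa\varphi$ for some $\kappa \in K_{0}^{\times}$. Evaluating at $\varepsilon_{k}$ gives $\sigma(c_{k})f_{k + j}c_{-k - j} = \kappa f_{k}$. By Proposition \ref{prop local}(b), this implies
$$\lambda(k + j) - \lambda(k) = 2v_{p}(c_{k}) - v_{p}(\kappa)$$
for every admissible $k$. These valuations are integers, because $K_{0}$ is unramified. So the left side has constant parity, contrary to Lemma \ref{lemma parity}. Hence $\mathcal{B} = K_{0}$ and $B = \qq_{p}$.
\end{proof}

\begin{thm} \label{thm criterion}
Let $p > d(N - 1)$ be a prime with $p \equiv -1 \pmod{N}$. Let $X$ be a hypersurface over a number field $F \subset \qq_{p}$ which is Eisenstein over $\qq_{p}$. If the image $G_{p}$ of $G_{F}$ in $\Sim(V_{p})$ contains an element $g$ such that $g - 1$ has rank $1$, then $G_{p}$ is open.
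\end{thm}

\begin{proof}
By Theorem \ref{thm main2}(b), the Lie algebra of $G_{p}$ acts absolutely irreducibly on $V_{p}$. Its derived algebra $\mathfrak{g}$ is therefore semisimple and absolutely irreducible, and it is normalized by $g$. We use the theorem of Kazhdan--Margulis, Gabber and Beukers--Heckman (\cite[Theorem 1.4]{katz}): over an algebraically closed field of characteristic $0$, an irreducible semisimple Lie subalgebra of $\End(V)$ which is normalized by a pseudoreflection is $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. Now $\mathfrak{g}$ preserves $\langle \cdot, \cdot \rangle$, and by irreducibility this is its only invariant bilinear form up to scalars. So $\mathfrak{g}$ is the full Lie algebra of isometries. The multiplier character has open image on $G_{p}$, so $G_{p}$ and $\Sim(V_{p})$ have the same Lie algebra.
\end{proof}

\begin{lemma} \label{lemma node}
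Let $X$, $t$ and $p$ be as in Theorem \ref{thm main1}. There is a prime $q \neq p$ such that some element of an inertia group at $q$ acts on $V_{p}$ as a reflection if $n$ is even, and as a nontrivial transvection if $n$ is odd.
\end{lemma}

\begin{proof}
We first find the singular members of the pencil $P_{T}$, for $T \neq 0$, over an algebraically closed field in which $de \neq 0$. Let $z_{i}$ be the term of $P_{T}$ with exponent $E_{i}$, including its coefficient. By (\ref{eq gamma}), on the torus $x_{1} \cdots x_{m} \neq 0$ we have
\begin{equation} \label{eq circuit}
z_{0}^{N} = T \prod_{i = 1}^{m} z_{i}^{\gamma_{i}}.
\end{equation}
Since $E_{0}, \dots, E_{m}$ generate $L$, the map $x \mapsto z$ identifies the torus in $\proj^{m - 1}$ with the subvariety (\ref{eq circuit}) of the torus in $\proj^{m}$. At a singular point we have $\sum_{i = 0}^{m} z_{i}E_{i} = 0$, so $(z_{0}, \dots, z_{m})$ is a multiple of $(-N, \gamma_{1}, \dots, \gamma_{m})$. If it were zero, we would have $x_{1} = 0$, and the partial derivatives would then give $x_{2} = \dots = x_{m} = 0$ in turn. So $P_{T} = 0$ is smooth unless $T$ equals
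$$t_{*} = (-N)^{N}\prod_{i = 1}^{m} \gamma_{i}^{-\gamma_{i}} = \pm\frac{e^{b}}{d^{N - \gamma_{1}}},$$
in which case it has exactly one singular point. Here $b$ is the number (\ref{eq betti}); the identity $(m - 1)N - \sum_{i \geq 2} (i - 2)\gamma_{i} = b$ follows on writing $\gamma_{i} = (-1)^{m - i}(e^{i - 1} + e^{i - 2})$. If $n$ is even, the only odd negative $\gamma_{i}$ is $\gamma_{1} = -1$, so the sign of $t_{*}$ is $(-1)^{N + 1} = (-1)^{d}$.

Over $\cc$, the Hessian at the singular point in logarithmic coordinates $\xi$ is $\sum_{i = 0}^{m} z_{i}(E_{i} \cdot \xi)^{2}$. This is the restriction of the nondegenerate form $\sum z_{i}\eta_{i}^{2}$ to the orthogonal complement of the isotropic vector $(1, \dots, 1)$. Its radical is thus the direction of scaling, and the singular point is an ordinary double point. The total space of the pencil is smooth there, since $\partial P_{T}/\partial T \neq 0$. By the Picard--Lefschetz formula, the local monodromy $g$ around $t_{*}$ is the reflection or transvection attached to a vanishing cycle. This cycle is nonzero, because the vanishing cycles of a hypersurface are conjugate up to sign and span its primitive cohomology.

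Now consider the integer $\Delta = d^{N - \gamma_{1}}(t - t_{*}) = d^{N - \gamma_{1}}t \mp e^{b}$. It is prime to each of $d$, $e$ and $t$, and it exceeds $1$ because $b < N$. We claim that $\Delta$ is not a square if $n$ is even. In that case $\Delta = d^{N + 1}t - (-1)^{d}e^{b} \equiv -1 \pmod{e}$. If $\Delta$ were a square, $-1$ would be a square modulo $e$, so $e \equiv 1 \pmod{4}$ or $e \equiv 2 \pmod{8}$. In the first case $\Delta \equiv 3 \pmod{4}$. In the second case $8 \mid N$, so $\Delta \equiv -d \equiv 5 \pmod{8}$. This proves the claim. We can therefore choose a prime $q \mid \Delta$ such that $v = v_{q}(t - t_{*})$ is positive, and is odd if $n$ is even. Note that $q \neq p$, since $p \mid t$.

Let $S$ be the spectrum of the strict Henselization of $\zz[T]$ at $(q, T - t)$. The hypersurface $P_{T} = 0$ is smooth over the complement $S^{\circ}$ of the regular divisor $T = t_{*}$, so its primitive $p$-adic cohomology is a lisse sheaf on $S^{\circ}$. This divisor has generic characteristic $0$, so ramification along it is tame. By Abhyankar's lemma (\cite[XIII, Corollaire 5.3]{sga1}), the group $\pi_{1}(S^{\circ})$ is procyclic and is cut out by the roots of $T - t_{*}$ of order prime to $q$. Its image is topologically generated by a conjugate of $g$. The point $T = t$ maps the inertia group at $q$ onto the subgroup of $v$th powers in $\pi_{1}(S^{\circ})$. So some inertia element acts on $V_{p}$ as a conjugate of $g^{v}$, which is a reflection for even $n$ and a nontrivial transvection for odd $n$.
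\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm main1}(a))]
Over $\qq_{p}$, the hypersurface $X$ is Eisenstein with $Q = 0$, and in particular it is smooth. Lemma \ref{lemma node} supplies the element required by Theorem \ref{thm criterion}.
\end{proof}

\begin{ex} \label{ex small}
Theorem \ref{thm main1} applies with $t = p = 107$, $1279$ and $127$ respectively to the quartic surface, quintic threefold and cubic fourfold
\begin{align*}
&107x_{1}^{4} + x_{1}x_{2}^{3} + x_{2}x_{3}^{3} + x_{3}x_{4}^{3} + x_{4}^{4} = 0, \\
&x_{1}^{5} + 1279\,(x_{1}x_{2}^{4} + x_{2}x_{3}^{4} + x_{3}x_{4}^{4} + x_{4}x_{5}^{4} + x_{5}^{5}) = 0, \\
&127x_{1}^{3} + x_{1}x_{2}^{2} + x_{2}x_{3}^{2} + x_{3}x_{4}^{2} + x_{4}x_{5}^{2} + x_{5}x_{6}^{2} + x_{6}^{3} = 0.
\end{align*}
Their Galois images are open in $\mathrm{GO}_{21}(\qq_{107})$, $\mathrm{GSp}_{204}(\qq_{1279})$ and $\mathrm{GO}_{22}(\qq_{127})$, the similitude groups of the respective pairings.
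\end{ex}

\section{Passing to the other primes} \label{S5}

The arguments so far concern only the prime $p$. To reach the other primes we use the following theorem of Serre (\cite{serre-ribet}; see also \cite[Proposition 6.12]{lp}): in a system of semisimple $\ell$-adic representations of $G_{\qq}$ whose Frobenius elements have rational characteristic polynomials independent of $\ell$, the rank of the Zariski closure of the image is independent of $\ell$. By \cite{deligne}, this applies to the semisimplifications of the $V_{\ell}$.

\begin{proof}[Proof (of Theorem \ref{thm main1}(b))]
Semisimplification changes the Zariski closure of $G_{\ell}$ only by a unipotent normal subgroup, so it does not affect the rank. By part (a) and Serre's theorem, this closure contains a maximal torus of $\Sim(V_{\ell})$. It therefore contains a maximal torus $\mathbf{T}$ of the isometry group. The weights of $\mathbf{T}$ on $V_{\ell} \otimes \bar{\qq}_{\ell}$ are $\pm\chi_{1}, \dots, \pm\chi_{r}$ with $\chi_{1}, \dots, \chi_{r}$ linearly independent, together with $0$ if $\dim V_{\ell}$ is odd. Each has multiplicity $1$.

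Let $W \subseteq V_{\ell}$ be a subrepresentation, and put $W' = W \cap W^{\perp}$. Since $W'$ is totally isotropic, its weights include neither $0$ nor any opposite pair. So if $W' \neq 0$, the character $\det W'$ has infinite order on $\mathbf{T}$. On the other hand, $\det W'$ is a Hodge--Tate character of $G_{\qq}$. Such a character is an integral power of the cyclotomic character times a character of finite order (\cite[Chapter III]{serre-abelian}). Hence some nonzero power of $\det W'$ agrees with a power of the multiplier on $G_{\ell}$, and thus on its Zariski closure. This power is trivial on $\mathbf{T}$. We conclude that $W' = 0$, so $V_{\ell} = W \oplus W^{\perp}$, and $V_{\ell}$ is semisimple.
\end{proof}

\end{document}
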